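\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Consecutive smooth numbers beyond the logarithmic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
It is conjectured that for fixed $h\neq0$ there are $x\rho(u)^{2+o(1)}$ integers
$n\le x$ such that $n(n+h)$ has no prime factor above $x^{1/u}$, where $\rho$ is
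the Dickman function and $u\to\infty$. The known methods apply only while
$\rho(u)$ exceeds a negative power of $\log x$. We prove the conjectured lower
bound whenever $\log\log x\le u=(\log x)^{o(1)}$, and the lower bound
$x\rho(u)^{O(1)}$ up to $u=(\log x)^{1/3-\ve}$. In particular, for infinitely
many $n$ all prime factors of $n(n+1)$ are at most
$\exp((\log n)^{2/3+\ve})$. The main tool is a dispersion estimate for the
equation $\pi v-qr=h$ with arbitrary coefficients on the long variable $v$,
which saves as much as the exponential of a power of $\log x$.
\end{abstract}

\section{Introduction}\label{sec1}

An integer is called $y$-smooth if its largest prime factor $P^+(n)$ is at most
$y$. In a wide range the proportion of $y$-smooth integers up to $x=y^u$ is
$\rho(u)^{1+o(1)}=u^{-(1+o(1))u}$ as $u\to\infty$ (see \cite{CEP}). One expects
$n$ and $n+1$ to be smooth independently of each other, so that there should be
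about $x\rho(u)^2$ smooth pairs up to $x$. At the extreme end of this heuristic
Erd\H os \cite{Er} conjectured that $P^+(n(n+1))<(\log n)^{2+\ve}$ infinitely
often.

Much less has been proved. Constructions based on cyclotomic polynomials give
infinitely many $n$ with $P^+(n(n+1))\le n^{O(1/\log\log\log n)}$ (see \cite{Sc}
and \cite{BW}). For fixed $u$ Hildebrand \cite{Hi} showed that smooth pairs have
positive lower density, and Ter\"av\"ainen \cite{Te}, building on \cite{Ta},
found their logarithmic density. The expansion of divisibility graphs
\cite{HR,Pi} led in \cite{TT} to an asymptotic formula, valid at most scales,
whose error term saves a small power of $\log x$. More recently, binary
correlations have been treated at all scales, for bounded multiplicative
functions in \cite{O1} and for higher divisor functions in \cite{Wa}; see also
\cite{O2} for smooth shifted primes. The savings in these correlation theorems
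are powers of $\log x$. Such savings cannot detect smooth pairs once $u$ grows
faster than $\log\log x/\log\log\log x$, and to our knowledge it was not known
whether there are infinitely many smooth pairs with $u=\log\log x$.

In this paper we pass this barrier. We obtain the conjectured lower bound
$x\rho(u)^{2+o(1)}$ in the range $\log\log x\le u=(\log x)^{o(1)}$, and we show
that
\[
P^+(n(n+1))\le\exp\big((\log n)^{2/3+\ve}\big)
\]
for infinitely many $n$. If the Dirichlet $L$-functions have a common zero-free
half-plane $\Re s>1-\delta$, then $2/3$ can be replaced by $1/2$. We prove
neither an asymptotic formula nor the conjecture of Erd\H os, which remains far
away.

We count solutions of $\pi v-qr=h$, where $q$ is a prime, $\pi$ is a product of
very small primes, and $v$ and $r$ are smooth. As in \cite{Ta,HR,Pi}, the
equation is multiplied by auxiliary integers, which turns the count into a
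quadratic form on a graph with short edges, and the graph is studied through high
traces. Dilation graphs also appear in \cite{O2}, and our treatment of the major
arcs follows the pattern of \cite{MR}. Two further points produce the large
saving. First, we let the number of prime factors of $\pi$ grow like a power of
$\log x$. This restricts $n+h$ to a thin set, but it raises the degree of the
graph by a much larger factor. Secondly, at such a degree all powers of $\log x$
are harmless, and so the combinatorial analysis of closed walks can be replaced
by decoupling and the matrix Chernoff inequality.

\section{Preliminaries and main results}\label{sec2}

Fix an integer $h\neq0$ and $\ve\in(0,1/10)$. Denote by $\Psi_h(x,y)$ the number
of integers $|h|<n\le x$ with $P^+(n(n+h))\le y$, and set
\[
L=\log x,\qquad u=\frac{\log x}{\log y},\qquad \sigma=\frac{\log u}{\log L}.
\]
Implied constants may depend on $h$ and $\ve$. All $o(1)$ terms tend to zero as
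$x\to\infty$, uniformly in $u$.

\begin{theorem}\label{thm2.1}
If $\log L\le u\le L^{1/3-\ve}$ then
\begin{equation}\label{2.1}
\Psi_h(x,y)\ge x\,u^{-(2+61\sigma/\ve+o(1))u}.
\end{equation}
In particular, $\Psi_h(x,y)\ge x\rho(u)^{2+o(1)}$ when $\log L\le u=L^{o(1)}$.
\end{theorem}

The right hand side of (\ref{2.1}) is $x^{1-o(1)}$. Taking $u=L^{1/3-\ve}$ and
renaming $\ve$, we get the following.

\begin{corollary}\label{cor2.2}
There are infinitely many $n$ with
$P^+(n(n+h))\le\exp((\log n)^{2/3+\ve})$. For every large $y$ the total number of
pairs of consecutive $y$-smooth integers is at least $\exp((\log y)^{3/2-\ve})$.
\end{corollary}

The exponent $1/3$ enters the proof only once, through the Vinogradov--Korobov
zero-free region. The same argument therefore gives a conditional extension.

\begin{theorem}\label{thm2.3}
Suppose that for some $\delta>0$ no Dirichlet $L$-function vanishes in
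$\Re s>1-\delta$. Then (\ref{2.1}) holds for $\log L\le u\le L^{1/2-\ve}$.
\end{theorem}

From now on $x$ is large and $\log L\le u\le L^{1/2-\ve}$. We measure savings and
losses in powers of $U=u^u$. Note that $L^{O(1)}e^{O(u)}=U^{o(1)}$. Set
\[
J=\lfloor L^{1-\ve}\rfloor,\qquad \nu=\lceil 20\sigma u/\ve\rceil,\qquad
P=\exp\big(u(\log L)^2\big).
\]
Then $\nu\to\infty$, $\nu\ll u$ and $L^\nu=U^{20/\ve+o(1)}$. Let $S$ be the set
of primes in $(L^3,2L^3]$ and let $R$ be the set of primes in $(P,2P]$. The
products of $\nu$ distinct primes from $S$ lie in $(L^{3\nu},2^\nu L^{3\nu}]$,
so some dyadic subinterval $(M,2M]$ contains a proportion at least $1/\nu$ of
them. Let $\Pi$ be the set of the products in this subinterval, and set
\[
Q=2M,\qquad \theta=\frac{|\Pi|}{M},\qquad \Delta=\binom{J+\nu}{\nu}.
\]
We have
\begin{equation}\label{2.2}
U^3\le Q\le U^{O(1)},\qquad \Delta\le Q,\qquad Q^{-1}\le\theta\ll1,\qquad
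U=P^{o(1)},\qquad P=y^{o(1)}.
\end{equation}
Since $\theta\ge(c/(\nu\log L))^\nu$ for some $c>0$, $\Delta\ge(J/\nu)^\nu$ and
$\nu^2\ll L^{1-2\ve}$, we also have
\begin{equation}\label{2.3}
\theta\ge u^{-3\nu}\ge U^{-61\sigma/\ve}\qquad\mbox{and}\qquad
\theta\Delta\ge L^{\ve\nu/2}\ge U^{10}.
\end{equation}
The first inequality bounds the cost of asking that $n+h$ have a divisor in
$\Pi$. The second says that the multiplicity $\Delta$, which this divisor will
create, outweighs that cost.

We write $e(\xi)=e^{2\pi i\xi}$, and otherwise $\pi$ denotes an element of $\Pi$.
The letters $q,q'$ denote elements of $R$. By $\tau$ and $\tau_3$ we denote the
divisor functions; each of their fixed moments on $[1,2x]$ is $L^{O(1)}$. The
number of primes in $S$ dividing $m$ is $\omega_S(m)$. Norms are $\ell^2$ norms
or operator norms, except that for real $\xi$ the symbol $\|\xi\|$ is the distance
to the nearest integer.

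In Section \ref{sec3} we define the operator attached to the equation
$\pi v-qr=h$ and bound its norm on a random window, when the position of the
window is uniform modulo all the primes involved. In Section \ref{sec4} we pass
to the windows which actually occur and deduce the dispersion estimate. Smooth
numbers appear only in Section \ref{sec5}, where we construct the weights, bound
the major arcs and complete the proofs.

\section{Norm estimates for independent residues}\label{sec3}

We will use the matrix Chernoff inequality (see \cite{Tr}, Theorem 1.1) in the
following form. If $X_i$ are independent positive semidefinite $n\times n$ random
matrices with $\|X_i\|\le b$, then for every $\ell>0$,
\begin{equation}\label{3.1}
\bbP\Big\{\Big\|\sum X_i\Big\|>2\Big\|\sum\bbE X_i\Big\|+b\ell\Big\}\le ne^{-\ell}.
\end{equation}

First we define a filter which removes the major arcs. Let
$H=\lfloor P/Q^3\rfloor$, and let $\Phi$ be the convolution operator on
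$\ell^2(\bbZ)$ with the Fourier multiplier
\begin{equation}\label{3.2}
\hat\Phi(\xi)=\sum_{c/g}\Big|\frac1H\sum_{n=1}^He\big(n(\xi-c/g)\big)\Big|^2,
\end{equation}
where $c/g$ runs over the reduced fractions in $[0,1)$ with $g\le Q$. Set
$\Xi=I-\Phi$. The kernel of $\Phi$ is real, even and supported on $|n|<H$. It is
bounded by $Q^2/H$, and its $\ell^1$ norm is at most $Q^2$. Let $\mathfrak M$ be
the set of $\xi$ with $\|\xi-c/g\|\le2Q/P$ for one of these fractions. As the
fractions are $Q^{-2}$-separated, the terms of (\ref{3.2}) other than the nearest
one contribute $O(Q^6/H^2)$. Hence
\begin{equation}\label{3.3}
|\hat\Xi|\le1\ \mbox{ everywhere},\qquad |\hat\Xi|\ll Q^{-4}\ \mbox{ on }\mathfrak M.
\end{equation}

Let $\cD$ be the set of products of $J$ distinct primes from $S$, and let
$\cA=\{d\pi:\,d\in\cD,\ \pi\in\Pi\}$. We do not require $d$ and $\pi$ to be
coprime. Each $a\in\cA$ has at most $\Delta$ representations $a=d\pi$. Sorting
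the elements of $\cA$ by their number $i$ of repeated primes, and using
$(J+\nu)^2\le|S|$, we find that
\begin{equation}\label{3.4}
|\cA|\le\sum_{i}\binom{|S|}{J+\nu-i}\binom{J+\nu}{i}\ll\binom{|S|}{J+\nu}
\le\frac{|\cD|}{\Delta}\binom{|S|}{\nu}\le\frac{\nu|\cD||\Pi|}{\Delta}.
\end{equation}
We write elements of $\ell^2(\cD\times\bbZ)$ as $\psi=(\psi_d)_{d\in\cD}$, and we
let $\Phi$ and $\Xi$ act on each $\psi_d$.

\begin{lemma}\label{lem3.1}
Set
\[
\cQ(\psi)=\sum_{q}\frac1q\sum_{a\in\cA}\sum_{v\in\bbZ}
\Big|\sum_{d\pi=a}\psi_d(\pi v-qh)\Big|^2.
\]
Then $\cQ(\psi)\ll\theta\Delta\|\psi\|^2$ and $\cQ(\Xi\psi)\ll\theta\|\psi\|^2$.
\end{lemma}

\begin{proof}
Take a Schwartz function $w_0\ge0$ which is at least $1$ on $[-2|h|,2|h|]$ and
whose Fourier transform is supported in $[-1,1]$. Replacing $qh$ by an arbitrary
integer $s$, we obtain by positivity that
\[
\cQ(\psi)\le\sum_{d\pi=d'\pi'}B_{\pi,\pi'}(\psi_d,\psi_{d'}),\qquad
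B_{\pi,\pi'}(f,f')=\frac1P\sum_{v,s}w_0(s/P)f(\pi v-s)\overline{f'(\pi'v-s)}.
\]
The sum of $w_0(s/P)$ over a residue class modulo $\pi$ is $O(P/M)$. By the
Cauchy--Schwarz inequality the last series converges absolutely and
$B_{\pi,\pi'}(f,f')\ll M^{-1}(\|f\|^2+\|f'\|^2)$. Each $d$ occurs in at most
$|\Pi|\Delta$ terms, and the first bound follows.

Next, suppose that $\hat f$ vanishes on $\mathfrak M$ and that $\pi\neq\pi'$. For
fixed $v$ the sum over $s$ equals
\begin{equation}\label{3.5}
\iint\hat f(\xi)\overline{\hat f'(\xi')}\,\Omega(\xi-\xi')\,
e\big(v(\pi\xi-\pi'\xi')\big)\,d\xi\,d\xi',
\end{equation}
where $\Omega(\eta)=\sum_sw_0(s/P)e(-s\eta)$ vanishes unless $\|\eta\|\le1/P$.
If $\xi\notin\mathfrak M$ then $\|(\pi-\pi')\xi\|>2Q/P$. So
$\|\pi\xi-\pi'\xi'\|>Q/P$ wherever the integrand is nonzero. Thus the numbers
(\ref{3.5}) are the Fourier coefficients of a finite measure on the circle which
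vanishes near $0$. They are absolutely summable, and therefore their sum is zero.

Consequently, if all $\hat\psi_d$ vanish on $\mathfrak M$ then only the terms with
$\pi=\pi'$ survive, and $\cQ(\psi)\ll\theta\|\psi\|^2$. For general $\psi$ we split
$\Xi\psi$ into its Fourier restrictions to $\mathfrak M$ and to the complement,
and apply the first bound together with (\ref{3.3}) to the former.
\end{proof}

Let $\kappa$ be the least integer with $\kappa!\ge Q^{20}$, and set $K=4^\kappa$.
By (\ref{2.2}), $\kappa\ll u$, and so $K=U^{o(1)}$. Call an integer $N$ good if
\[
\sum_{p\in S}\min(v_p(N),2)\le J+2\kappa,
\]
where $v_p$ is the $p$-adic valuation. For $d\in\cD$ we have
\begin{equation}\label{3.6}
\omega_S(m)\le\kappa\ \Longrightarrow\ dm\mbox{ is good}\ \Longrightarrow\
\omega_S(m)\le2\kappa.
\end{equation}
Call a triple $(q,a,N)\in R\times\cA\times\bbZ$ active if $qa\mid N$ and $N$ is
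good. Let $V_q$ be the operator from $\ell^2$ of the active triples with first
coordinate $q$ to $\ell^2(\cD\times\bbZ)$, given on the standard basis by
\[
V_q\delta_{(q,a,N)}=\sum_{d\pi=a}\delta_{(d,\,N/d-qh)}.
\]

\begin{lemma}\label{lem3.2}
We have $\|V_q\|^2\le\Delta K$, and $\|V_q^*\Xi V_{q'}\|\le2K$ for $q\neq q'$.
\end{lemma}

\begin{proof}
The matrix of $V_q$ has entries $0$ and $1$, with at most $\Delta$ ones in each
column. A row $(d,n)$ determines $N=d(n+qh)$, and its ones correspond to divisors
$\pi$ of $N/d$. By (\ref{3.6}) there are at most $K$ of them. The Schur test gives
the first bound.

Let $E_q$ be the projection onto the coordinates $(d,n)$ with $q\mid n$, so that
$V_q=E_qV_q$. A one in the column $(q,a,N)$ of $E_{q'}V_q$ requires
$\pi\cdot(N/a)\equiv qh\pmod{q'}$. Since $q'\nmid qh$ and $\pi<q'$, at most one
$\pi$ satisfies this congruence. Hence $\|E_{q'}V_q\|^2\le K$ and
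\[
\|V_q^*V_{q'}\|=\|(E_{q'}V_q)^*(E_qV_{q'})\|\le K.
\]
As $2H<P$, the matrix $E_q\Phi E_{q'}$ has at most one nonzero entry in each row
and each column. So $\|V_q^*\Phi V_{q'}\|\le\Delta KQ^2/H\le1$.
\end{proof}

Let $\Gamma$ be the symmetric matrix, indexed by the active triples, whose
$(q,q')$ block is $V_q^*\Xi V_{q'}$ for $q\neq q'$ and zero for $q=q'$. It is the
restriction to the active triples of the matrix $\Gamma^0$ with the entries
\begin{equation}\label{3.7}
\Gamma^0\big((q,a,N),(q',a',N')\big)=\one_{q\neq q'}
\sum_d\check\Xi\Big(\frac{N-N'}{d}-(q-q')h\Big).
\end{equation}
Here $\check\Xi$ is the kernel of $\Xi$, and the sum is over $d\in\cD$ with
$a/d,\,a'/d\in\Pi$ and $d\mid N-N'$. The matrix $\Gamma^0$ is invariant under
simultaneous translation of $N$ and $N'$. The absolute values of the entries in
each of its rows have sum at most
\begin{equation}\label{3.8}
\Delta(1+Q^2)|R||\Pi|\le P^2.
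\end{equation}
Set $W=\lceil P^5(2L^3)^J\rceil$. Then (\ref{3.7}) vanishes unless
$|N-N'|\ll W/P^4$. Denote by $\Gamma_Y$ the restriction of $\Gamma$ to the window
$Y<N\le Y+W$. Its size is at most $n_0=|R||\cA|W$, and $\log n_0\ll J\log L$.
Finally, set $k=\lceil L^{1-\ve/2}/\log P\rceil$. Then
\begin{equation}\label{3.9}
n_0P=e^{o(uk)}\qquad\mbox{and}\qquad k\log P\ll L^{1-\ve/2}.
\end{equation}

\begin{lemma}\label{lem3.3}
Let $Y$ be uniformly distributed modulo $\prod_{p\in S}p^2\prod_{q\in R}q$. Then
$\bbE\|\Gamma_Y\|^{2k}\le2\Lambda^{2k}$, where $\Lambda=CKL^3\sqrt{\theta\Delta}$
and $C$ is a constant.
\end{lemma}

\begin{proof}
Condition on $Y\equiv Y_0$ modulo $\prod_{p\in S}p^2$. Then $Y-Y_0$ is a multiple
of every $a\in\cA$ and every $d\in\cD$. Subtract $Y-Y_0$ from each position $N$,
and subtract $(Y-Y_0)/d$ from the second coordinate of each $(d,n)$. This
commutes with $\Xi$ and preserves goodness. The window becomes $(Y_0,Y_0+W]$, and
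the condition $q\mid N$ becomes $N\equiv Y_0-Y\pmod q$. In this proof $V_q$
denotes the restriction to the window, written in the new coordinates. These
operators are independent for different $q$, they satisfy Lemma \ref{lem3.2}, and
$\sum_q\bbE\|V_q^*\psi\|^2\le\cQ(\psi)$. By Lemma \ref{lem3.1},
\begin{equation}\label{3.10}
\Big\|\sum_q\bbE V_qV_q^*\Big\|\ll\theta\Delta,\qquad
\Big\|\sum_q\Xi\,(\bbE V_qV_q^*)\,\Xi\Big\|\ll\theta.
\end{equation}
By positivity the same bounds hold for any subsum.

Fix a partition $R=A\cup B$. Let $V_A$ be the row of operators $(V_q)_{q\in A}$,
and define $V_B$ in the same way. We apply (\ref{3.1}) three times with
$\ell=L^3$. All the matrices involved have size at most $e^L$. First, outside an
event of probability $e^{L-\ell}$,
\begin{equation}\label{3.11}
\|V_A\|^2=\Big\|\sum_{q\in A}V_qV_q^*\Big\|\ll\Delta K\ell.
\end{equation}
Secondly, fix $q'\in B$ and a value of $Y$ modulo $q'$. By (\ref{3.10}) and Lemma
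\ref{lem3.2}, outside an event of the same probability,
\begin{equation}\label{3.12}
\|V_A^*\Xi V_{q'}\|^2=\Big\|\sum_{q\in A}V_{q'}^*\Xi V_qV_q^*\Xi V_{q'}\Big\|
\ll\theta\Delta K+K^2\ell\ll\theta\Delta K^2\ell.
\end{equation}
There are at most $2P^2$ choices of $q'$ and its residue. Thirdly, fix the residues
modulo the primes in $A$ so that (\ref{3.11}) holds and (\ref{3.12}) holds for all
these choices. Applying (\ref{3.1}) to the residues modulo the primes in $B$, we get
\[
\|V_A^*\Xi V_B\|^2=\Big\|\sum_{q'\in B}V_A^*\Xi V_{q'}V_{q'}^*\Xi V_A\Big\|
\ll\theta\cdot\Delta K\ell+\theta\Delta K^2\ell\cdot\ell.
\]
Thus, for $C$ large, $\|V_A^*\Xi V_B\|\le\Lambda/4$ outside an event of probability
$e^{-\ell/2}$. On that event we use the bound $P^2$ given by (\ref{3.8}). In view
of (\ref{3.9}) this yields $\bbE(4\|V_A^*\Xi V_B\|)^{2k}\le2\Lambda^{2k}$.

Since the diagonal blocks of $\Gamma_Y$ vanish, $\Gamma_Y$ is the average, over all
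partitions, of four times its $A\times B$ part $V_A^*\Xi V_B$. The lemma follows by
convexity.
\end{proof}

\section{Windows and the dispersion estimate}\label{sec4}

The modulus in Lemma \ref{lem3.3} is far larger than the range of $Y$ available to
us. However, each term in the trace of $\Gamma_Y^{2k}$ involves only $2k$
positions, and this allows a comparison by truncated inclusion--exclusion.

\begin{lemma}\label{lem4.1}
In any interval of at least $x$ consecutive integers, the proportion of $Y$ with
$\|\Gamma_Y\|>e^u\Lambda$ is at most $e^{-uk}$.
\end{lemma}

\begin{proof}
Write the positions as $N=Y+n$ with $1\le n\le W$. Then
$\operatorname{tr}\Gamma_Y^{2k}$ is a sum over closed paths
$(q_i,a_i,n_i)_{i\le2k}$. Each term is a product of entries of $\Gamma^0$, which
does not depend on $Y$, times the indicator $f(Y)$ of the event that all the
triples $(q_i,a_i,Y+n_i)$ are active. By (\ref{3.8}) and (\ref{3.9}) the absolute
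values of the products have sum at most $n_0P^{4k}\le P^{5k}$.

Fix a path. Then $f(Y)=f_0(Y)f_1(\cH(Y))$, where $f_0$ is the indicator of the
congruences $q_i\mid Y+n_i$, the function $f_1$ takes values in $\{0,1\}$, and
\[
\cH(Y)=\{(p,\,Y\bmod p^2):\ p\in S,\ p\mid(Y+n_1)\cdots(Y+n_{2k})\}.
\]
By M\"obius inversion, $f_1(\cH)=\sum_{I\subset\cH}c(I)$ with $|c(I)|\le2^{|I|}$.
Let $m=\lceil10k\log P\rceil$ and keep only the terms with $|I|<m$. The error is
zero if $|\cH|<m$, and otherwise it is at most
\begin{equation}\label{4.1}
1+\sum_{i<m}2^i\binom{|\cH|}{i}\le3^m\binom{|\cH|}{m}.
\end{equation}
For each $I$ the set $\{Y:\,f_0(Y)=1,\ I\subset\cH(Y)\}$ is empty or a residue
class. Its frequency in our interval therefore differs from its density by at most
$1/x$. There are fewer than $L^{10}$ possible pairs $(p,\,Y\bmod p^2)$, so these
discrepancies change the truncated sum and the majorant (\ref{4.1}) by
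$O(L^{11m}/x)$. Over a full period the mean of (\ref{4.1}) is at most
$3^m(2k\sum_{p\in S}1/p)^m/m!\le e^{-m}$. By (\ref{3.9}), the means of $f$ over
the interval and over a period differ by $O(P^{-10k})$.

Summing over the paths and using Lemma \ref{lem3.3}, we see that the mean of
$\operatorname{tr}\Gamma_Y^{2k}$ over the interval is at most
$2n_0\Lambda^{2k}+1$. It remains to apply Markov's inequality and (\ref{3.9}).
\end{proof}

Set $X=x/100$. For a function $G$ supported on $(|h|,x]$ put
$G^{(q)}(n)=\one_{q\mid n}\,G(n/q+h)$. A positive integer up to $2Px$ has at most
$L$ prime factors in $R$, and so
\begin{equation}\label{4.2}
\Big\|\sum_qG^{(q)}\Big\|^2\le L\sum_q\|G^{(q)}\|^2\le LP\|G\|^2.
\end{equation}
The next lemma is the dispersion estimate. It assumes nothing about the
coefficients beyond their size.

\begin{lemma}\label{lem4.2}
Let $\gamma$ be a real function supported on $[X/(8M),32X/M]$ with
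$|\gamma|\le U^{1+o(1)}\tau$. Set $G=\one_\Pi*\gamma$ and $F=\sum_qG^{(q)}$, where
$*$ is Dirichlet convolution. Then
\begin{equation}\label{4.3}
\sum_r\Big|\sum_qG(qr+h)\Big|^2\le\langle\Phi F,F\rangle+xP\theta^2U^{-3+o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{2.2}), any term of size $O(xPQ^{-3})$ is admissible. Note that
$|G|\le U^{1+o(1)}\tau_3$, so that $\|G\|^2\le xU^{2+o(1)}$. Expand the square in
(\ref{4.3}). The terms with $q=q'$ give at most $L\|G\|^2$, which is admissible.
For $q\neq q'$ the substitution $n=qq'r$ shows that
$\sum_rG(qr+h)G(q'r+h)=\langle G^{(q')},G^{(q)}\rangle$. Since $\Phi$ is positive
semidefinite, these terms give at most $\langle\Phi F,F\rangle+\cB(G)$, where
\[
\cB(G)=\sum_{q\neq q'}\langle\Xi G^{(q')},G^{(q)}\rangle.
\]

Define a vector on the active triples by $\phi(q,a,N)=\gamma(N/(qa))$, and let
$G_d(m)=G(m)\one_{\{dm\ {\rm good}\}}$. Directly from the definition, $V_q$ maps
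the $q$-th block of $\phi$ to $(G_d^{(q)})_{d\in\cD}$. Hence
\begin{equation}\label{4.4}
\langle\Gamma\phi,\phi\rangle=\sum_{d\in\cD}\cB(G_d).
\end{equation}
By (\ref{3.6}), $G-G_d$ is supported on the integers $m\le x$ with
$\omega_S(m)>\kappa$, and there are at most $x/\kappa!\le xQ^{-20}$ of them. So
$\|G-G_d\|^2\le xU^{2+o(1)}Q^{-10}$ by the Cauchy--Schwarz inequality. By
(\ref{3.3}) and (\ref{4.2}) the bilinear form associated with $\cB$ has norm
$O(LP)$. Therefore
\begin{equation}\label{4.5}
\cB(G)=|\cD|^{-1}\langle\Gamma\phi,\phi\rangle+O(xPQ^{-3}).
\end{equation}

Let $\phi_Y$ be the restriction of $\phi$ to the window $(Y,Y+W]$. It vanishes
unless $-W<Y\le xW$. Two positions $N,N'$ at distance less than $W$ lie in exactly
$W-|N-N'|$ common windows. By (\ref{3.8}) and the choice of $W$,
\[
\langle\Gamma\phi,\phi\rangle=\frac1W\sum_Y\langle\Gamma_Y\phi_Y,\phi_Y\rangle
+O(P^{-2}\|\phi\|^2).
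\]
The windows with $\|\Gamma_Y\|\le e^u\Lambda$ contribute at most
$e^u\Lambda\|\phi\|^2$. By Lemma \ref{lem4.1} there are at most $2xWe^{-uk}$ other
windows. Moreover,
$\sum_Y\|\phi_Y\|^4\le n_0W\sum|\phi|^4\le n_0^2WxU^5$. Thus, by (\ref{3.8}),
(\ref{3.9}) and the Cauchy--Schwarz inequality, the other windows contribute
\[
\ll\frac{P^2}{W}\big(xWe^{-uk}\big)^{1/2}\big(n_0^2WxU^5\big)^{1/2}\ll x.
\]
Finally, (\ref{3.4}) gives
$\|\phi\|^2\le|R||\cA|\|\gamma\|^2\le|\cD|\,xP\theta\Delta^{-1}U^{2+o(1)}$, while
$e^u\Lambda=U^{o(1)}\sqrt{\theta\Delta}$. Substituting in (\ref{4.5}), we obtain
\[
|\cB(G)|\le xP\theta^2(\theta\Delta)^{-1/2}U^{2+o(1)}+O(xPQ^{-3}),
\]
and (\ref{4.3}) follows from (\ref{2.3}).
\end{proof}

\section{Smooth weights and the major arcs}\label{sec5}

We need weights on the $y$-smooth integers which have mean about $1$, have size
about $U$, and have small Dirichlet polynomials. Let $x/y\le V\le x$, and set
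\[
s=\lceil uL^{-\ve/4}\rceil,\qquad Z=16V/y^{s+1}=x^{1-o(1)},\qquad
I=(2^{-1/s}y,\,y].
\]
By a random prime from an interval we mean one chosen with probability
proportional to $1/p$.

Let $m_1$ be a product of $s$ independent random primes from $I$, so that
$y^s/2<m_1\le y^s$. Independently, draw random primes $p_1,p_2,\dots$ from
$(y^{1-1/\log u},y]$, and stop at the first $i$ for which
$Z'=Z/(p_1\cdots p_i)\le y^2$. Then $Z'>y$ and $i\le u+O(u/\log u)$. Multiply
$p_1\cdots p_i$ by three random primes from $(Z'^{1/3},(2Z')^{1/3}]$, and call the
result $m_2$. Thus $Z<m_2\le2Z$. Define $b_1$ and $b_2$ by
$\bbP\{m_j=m\}=b_j(m)/m$, and put $b=b_1*b_2$.

\begin{lemma}\label{lem5.1}
We have $\sum b(m)/m=1$ and $b_2,\,b\le U^{1+o(1)}$. If $b(m)\neq0$ then
$V<my/8\le4V$, and all prime factors of $m$ lie in $(y^{1/3},y]$.
\end{lemma}

\begin{proof}
Only the upper bounds need an argument. By the prime number theorem, the sums of
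$1/p$ over the three kinds of intervals are $\gg L^{-2}$, $\gg1/\log u$ and
$\gg1/L$, respectively. A given value of $m_2$ arises from at most $(i+3)!$
sequences of primes. Hence
$b_2\ll(i+3)!\,(O(\log u))^iL^3\le U^{1+o(1)}$. A given $m$ has at most $2u$ prime
factors, so $b\le(2uL^3)^s\max b_2$, and $s\log L=o(u\log u)$.
\end{proof}

Fix a smooth function $0\le w\le1$ which is supported in $[1/8,8]$ and equals $1$
on $[1/4,4]$. Set
\begin{equation}\label{5.1}
\beta_V(v)=\sum_{jm=v}w\Big(\frac{8j}{y}\Big)b(m),\qquad
\beta^\sharp_V(v)=\sum_m\frac{b(m)}{m}\,w\Big(\frac{8v}{my}\Big).
\end{equation}
Both functions are nonnegative and supported in $[V/8,32V]$. The first is
supported on $y$-smooth integers and is at most $U^{1+o(1)}\tau$. The second is at
most $1$ and equals $1$ on $[V,4V]$.

We will use three standard facts about Dirichlet polynomials. The first two are
the mean value theorem and the Hal\'asz--Montgomery inequality (\cite{IK}, Theorems
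9.1 and 9.6). If $D(t)=\sum_{n\le N}a_nn^{-it}$ and $\cT_0\subset[-T,T]$ is
$1$-separated, then
\begin{equation}\label{5.2}
\int_{-T}^T|D|^2\,dt\ll(T+N)\sum|a_n|^2,\qquad
\sum_{t\in\cT_0}|D(t)|^2\ll\big(N+|\cT_0|\sqrt T\big)\log(2T)\sum|a_n|^2.
\end{equation}
The third is Lemma 8 of \cite{MR}. If $|a_q|\le1$ and
$|\sum_qa_qq^{-1-it}|\ge1/B$ for all $t\in\cT_0$, then
\begin{equation}\label{5.3}
|\cT_0|\ll T^{2\log B/\log P}B^2\exp\Big(\frac{2\log T\log\log T}{\log P}\Big).
\end{equation}

\begin{lemma}\label{lem5.2}
Assume the hypotheses of Theorem \ref{thm2.1} or of Theorem \ref{thm2.3}. Let
$\gamma=\beta_V-\beta_V^\sharp$. For $R'\subset R$ and a residue class $c$ modulo
$g\le Q$ set
\[
C(t)=\frac1P\sum_{q\in R'}q^{-it},\qquad
D(t)=\frac1V\sum_{v\equiv c\,(g)}\gamma(v)v^{-it}.
\]
Then for every fixed $A$,
\[
\int_{|t|\le xU^A}|C(t)D(t)|^2\,dt\ll_AU^{-A}.
\]
\end{lemma}

\begin{proof}
Every $m$ in (\ref{5.1}) is coprime to $g$, so the condition $jm\equiv c$ places
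$j$ in one class modulo $g$. Compare the sums over $j$ and over $v$ with integrals.
This shows that the contributions of $\beta_V$ and of $\beta_V^\sharp$ to $D(t)$ are
both equal to
\[
\frac1{gV}\int\beta_V^\sharp(v)v^{-it}\,dv+O\Big(\frac{1+|t|}{y}\Big).
\]
Hence the range $|t|\le\sqrt y$ contributes $O(y^{-1/2})$. By (\ref{5.2}), the set
where $|C(t)|\le P^{-1/20}$ contributes $O(P^{-1/10}U^{A+3}x/V)$. This is
acceptable if $x/V\le U^{O(1)}$. It is the only case that we need, and we take it
as a standing assumption of the lemma, with the implied constant depending on the
exponent.

Let $\cT$ be the rest of the range. By (\ref{5.3}) it is covered by $O(x^{1/9})$
unit intervals. By partial summation and van der Corput's first and second
derivative tests, the contribution of $\beta_V^\sharp$ to $D(t)$ is
$O(|t|^{-1}+x^{-1/3})$ on $\cT$. Its square integrates over $\cT$ to $O(y^{-1/2})$.

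It remains to treat $\beta_V$ on $\cT$. For every character $\chi$ modulo $g$ and
$\sqrt y\le|t|\le x^2$ we have
\begin{equation}\label{5.4}
\Big|\sum_{p\in I}\chi(p)p^{-it}\Big|\le y\exp(-2L^{\ve/2}).
\end{equation}
Indeed, in the case of Theorem \ref{thm2.1} we have $\log g\le L^{1/3}$. By the
Vinogradov--Korobov theorem (see \cite{Mo}, Chapter 9), the $L$-function of $\chi$
then has no zeros with real part at least $1-2\eta$ and imaginary part between $1$
and $2x^2$ in absolute value, where $\eta\gg L^{-2/3}(\log L)^{-1/3}$. Perron's
formula truncated at height $|t|/2$ meets neither the pole nor a real zero, and it
bounds the sum by $L^{O(1)}(y^{1-\eta}+\sqrt y)$. This gives (\ref{5.4}) because
$\log y\ge L^{2/3+\ve}$. In the case of Theorem \ref{thm2.3} the same argument
applies with a fixed $\eta>0$.

Split the sum over $v=jm_1m_2$ into at most $Q^3$ products of three sums, according
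to the classes of $j$, $m_1$ and $m_2$ modulo $g$. Recall that
$V\asymp y\cdot y^s\cdot Z$. The sum over $j$ is $O(y)$. Expanding the condition on
$m_1$ in characters and using (\ref{5.4}) for each of the $s$ primes, we see that
the sum over $m_1$ is at most
\[
y^s\exp(-sL^{\ve/2})\le y^s\exp(-uL^{\ve/4}).
\]
By the second inequality in (\ref{5.2}), the square of the sum over $m_2$ integrates
over $\cT$ to $O(Z^2U^3)$. The total contribution is
$O(Q^6U^3\exp(-2uL^{\ve/4}))$, which is smaller than any fixed power of $U^{-1}$.
\end{proof}

\begin{lemma}\label{lem5.3}
Let $V=X/M$ and $\gamma=\beta_V-\beta^\sharp_V$, and define $F$ as in Lemma
\ref{lem4.2}. Under the hypotheses of either theorem,
$\langle\Phi F,F\rangle\ll xPQ^{-3}$.
\end{lemma}

\begin{proof}
Here $x/V\le U^{O(1)}$ by (\ref{2.2}), so Lemma \ref{lem5.2} applies. By
(\ref{3.2}) it suffices to show, for each fraction $c/g$, that
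$\sum_{z\in\bbZ}|\Sigma(z)|^2\ll xPQ^{-5}$, where
\[
\Sigma(z)=\frac1H\sum_{z<q\pi v-qh\le z+H}\gamma(v)\,
e\Big(-\frac cg(q\pi v-qh)\Big).
\]
Divide the triples $(q,\pi,v)$ into $O(Q^9)$ classes by fixing $\pi$, the residues
of $q$ and $v$ modulo $g$, and an interval $(q_0,q_0+H/Q^3]$ which contains $q$. In
each class the exponential is constant. Put $T_0=xQ^6$, and in each class replace
the indicator of the range of summation by
\[
T_0\int_{z+q_0h}^{z+q_0h+H}\one\{\zeta<q\pi v\le\zeta e^{1/T_0}\}\,
\frac{d\zeta}{\zeta}.
\]
This weight lies in $[0,1]$, and it agrees with the indicator unless $q\pi v-qh$ is
within $O(H/Q^3)$ of $z$ or of $z+H$. Let $F^+$ be defined like $F$, with $|\gamma|$
in place of $\gamma$. By (\ref{4.2}), the total change in $\Sigma$ has squared norm
\[
\ll Q^{-6}\|F^+\|^2\le Q^{-6}xPU^{2+o(1)}\le xPQ^{-5}.
\]

Now fix a class, and let $B(\zeta)$ be the sum of $\gamma(v)$ over its triples with
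$\zeta<q\pi v\le\zeta e^{1/T_0}$. The function $B$ is supported on $\zeta\asymp xP$.
By the Cauchy--Schwarz inequality and the Plancherel formula for the Mellin
transform, the contribution of the class has squared norm
\begin{equation}\label{5.5}
\ll T_0^2\int|B(\zeta)|^2\frac{d\zeta}{\zeta^2}
\ll xP\int_{-\infty}^\infty|C(t)D(t)|^2\min\Big(1,\frac{T_0^2}{t^2}\Big)dt,
\end{equation}
with $C$ and $D$ as in Lemma \ref{lem5.2}. By that lemma the range $|t|\le xU^A$
contributes $O(U^{-A})$ to the last integral. By (\ref{5.2}),
$\int_{-T}^T|CD|^2\,dt\ll(1+T/(PV))U^3$. Summing over dyadic $T$, we see that the
remaining range contributes $O(U^3Q^{12}U^{-2A})$. Since $A$ is arbitrary and
$Q\le U^{O(1)}$, the sum over the classes is acceptable.
\end{proof}

We can now complete the proofs of Theorems \ref{thm2.1} and \ref{thm2.3}. Let
$\alpha=\beta_{X/P}$, $\beta=\beta_{X/M}$ and $\beta^\sharp=\beta^\sharp_{X/M}$, and
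set
\[
\mathcal N=\sum_{\pi v-qr=h}\alpha(r)\beta(v),\qquad
\mathcal N^\sharp=\sum_{\pi v-qr=h}\alpha(r)\beta^\sharp(v).
\]
We have $\|\alpha\|^2\le U^{2+o(1)}x/P$. By the Cauchy--Schwarz inequality in $r$
together with Lemmas \ref{lem4.2} and \ref{lem5.3},
\begin{equation}\label{5.6}
|\mathcal N-\mathcal N^\sharp|\le x\theta\,U^{-1/2+o(1)}.
\end{equation}

To bound $\mathcal N^\sharp$ from below, write $r=jm$ as in (\ref{5.1}), and fix
$q$, $m$ and $\pi$. Then $X<qmy/8\le8X$, and $qm$ is coprime to $\pi$. Keep only the
$j$ for which
\[
3X\le qmj\le7X/2\qquad\mbox{and}\qquad qmj\equiv-h\pmod\pi.
\]
For these $j$ we have $w(8j/y)=1$ and $\beta^\sharp((qmj+h)/\pi)=1$. Since
$X/(qm)\ge y/64$ is much larger than $\pi$, their number is at least $X/(4qm\pi)$.
Hence
\[
\mathcal N^\sharp\ge\frac X4\sum_q\frac1q\sum_m\frac{b(m)}m\sum_\pi\frac1\pi
\gg\frac{x\theta}{L},
\]
and by (\ref{5.6}) also $\mathcal N\gg x\theta/L$.

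For every nonzero term of $\mathcal N$ the integer $n=qr$ is counted by
$\Psi_h(x,y)$. The terms with a given $n$ have total weight at most
$U^{2+o(1)}\tau_3(n)\tau_3(n+h)$. For any fixed $\lambda>1$, H\"older's inequality
now gives
\[
\Big(\frac{\Psi_h(x,y)}{x}\Big)^{1-1/\lambda}\ge\theta\,U^{-2-o(1)}
\ge U^{-2-61\sigma/\ve-o(1)},
\]
where we used (\ref{2.3}). Since $\lambda$ is arbitrary and $\sigma\le1/2$, this
proves (\ref{2.1}). \qed

\section{Concluding remarks}\label{sec6}

The range of the method is determined by two requirements. In (\ref{2.3}) the
multiplicity $\Delta\approx(J/\nu)^\nu$ must exceed $1/\theta\approx\nu^\nu$ by a
power of $u^u$, which forces $J$ to be larger than about $u^2$. In Lemma
\ref{lem4.1} the logarithm of the size of a window, which is about $J$, must be
smaller than $\log x$. So even under the generalized Riemann hypothesis our argument
stops near $y=\exp(\sqrt{\log x})$.

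We count only pairs in which $n+h$ has $\nu$ prime factors close to $(\log x)^3$.
These should form a vanishing proportion of all smooth pairs, and this is why we
obtain no upper bound. It also accounts for the term $61\sigma/\ve$ in (\ref{2.1}).
It would be interesting to remove this term when $u$ is a power of $\log x$.

The identity (\ref{4.4}) relies on the fact that $G$ depends linearly on a function
of the single integer $v$. For three consecutive integers $G$ would be replaced by a
product of two such functions, and we do not know an analogue of Lemma \ref{lem4.2}
in that case.

\end{document}
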